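# The Einstein relation for interacting Brownian particles at arbitrary density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the gradient stochastic dynamics of a classical continuous system in $\mathbb R^d$, $d\ge3$, with a smooth repulsive pair potential of finite range, and we pull one particle by a small constant force $h$. The Einstein relation asserts that the long-time velocity of this particle is $Dh+o(|h|)$, where $D$ is its self-diffusion matrix. We prove this relation at every activity and temperature at which the pure phases share their density and their self-diffusion matrix, in particular whenever the translation invariant Gibbs measure is unique. No smallness, mixing or spectral gap condition is imposed. Without any assumption on the phases, we show that the mobility is strictly positive and is bounded on both sides in terms of the self-diffusion matrices of the coexisting phases. In the one-phase region we also expand the logarithmic moment generating function of the displacement to second order, uniformly in time. This yields an almost sure Einstein relation and the moderate deviation principle on all scales between $\sqrt t$ and $t$.

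*Mathematics Subject Classification.* Primary: 60K35, 82C22. Secondary: 60F10, 60J46.

## 1 Introduction

The gradient stochastic dynamics describes infinitely many Brownian particles in $\mathbb R^d$ which interact through a pair potential $\phi$. We give one particle the label $0$ and let a constant force $h\in\mathbb R^d$ act on it alone:
$$dx_i(t)=-\sum_{j\ne i}\nabla\phi(x_i(t)-x_j(t))\,dt+\delta_{i0}\,h\,dt+\sqrt2\,dB_i(t).\tag{1.1}$$
The system starts from a translation invariant Gibbs measure $\mu$ of activity $z$, conditioned to have the particle $0$ at the origin. We put $X_t=x_0(t)$.

For $h=0$ this dynamics goes back to Lang [La]. Guo and Papanicolaou [GP], De Masi, Ferrari, Goldstein and Wick [DFGW], and Osada [Os1] showed that, for ergodic $\mu$, the rescaled path $\epsilon X_{t/\epsilon^2}$ converges to a Brownian motion with covariance $2D$; see also [CFG]. The Einstein relation predicts that the same matrix governs the response to the force:
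$$\lim_{h\to0}\ \limsup_{t\to\infty}\ \frac1{|h|}\Big|\frac{\mathbf E^hX_t}{t}-Dh\Big|=0.\tag{1.2}$$

Kondratiev, Lytvynov and Röckner [KLR] compared the gradient dynamics with a second one, which has no drift and in which a particle of energy $W$ has mobility $e^W$. They studied its density fluctuations at low activity and proposed the tagged particle as a further subject. For their dynamics the response problem has a simple informal answer: the drift $e^Wh$ preserves the law of the environment seen from the particle, so the velocity is linear in $h$. In (1.1), by contrast, the particle leaves a wake, and its steady state is unknown. Two features of [KLR] are nevertheless central below. One is the representation of the Dirichlet form through the energy of one added particle, and the other is the field $e^Wh$.

The difficulty in (1.2) is the order of the limits. Lebowitz and Rost [LR] proved a version of the relation with forces of order $t^{-1/2}$, for which the driven process stays contiguous to equilibrium. With $t\to\infty$ first, it is known for environments with a spectral gap [KO] and for static environments with a finite range of dependence [GMP, BX]. The closest result is that of Loulakis [Lo1, Lo2] for exclusion processes in $d\ge3$. There the invariant measures are product measures and the occupation numbers are bounded. We are not aware of a published proof of (1.2) for the system (1.1).

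In this paper $d\ge3$, and $\phi$ is smooth, repulsive and of finite range. Let $\rho_\pm$ be the extreme densities of the pure phases at activity $z$, and let $D_\pm$ be the extreme eigenvalues of their self-diffusion matrices. We prove that, **for every** $z>0$, each limit point $v$ of $\mathbf E^hX_t/(t|h|)$, as $h\to0$, $h/|h|\to\hat h$ and $t|h|\to\infty$, satisfies
$$0<\frac{\rho_-}{\rho_+}D_-\le v\cdot\hat h\le|v|\le D_+ .$$
If the pure phases share their density and their matrix $D$, then (1.2) holds (Theorem 6.1). If there is only one phase, we prove much more (Theorem 7.1): for small $\theta$ and $h$, uniformly in $t$,
$$\log\mathbf E^he^{\theta\cdot X_t}=t\,\theta\cdot D(\theta+h)+t\,o(|\theta|^2+|h|^2),$$
up to a term of order $|\theta|$ that does not grow with $t$.

Our general plan follows Loulakis. An entropy bound makes the Dirichlet form of the driven state small, transience brings this state close to equilibrium, and a theorem on closed forms identifies the correction. The new task is to carry out the last two steps with unbounded local densities and with no information on correlations.

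The paper is arranged as follows. Section 2 introduces the Gibbs measures and the process. In Section 3 we show that a state with small Dirichlet form cannot surround the tagged particle by dense clusters. The proof removes particles from the front of a weighted chain; it was suggested by the exterior condition for kinetically constrained models in [MT].

In Section 4 we characterize closed fields. For the exclusion process this was done in [LOV] with the help of a spectral gap, which we replace by an average over the position of the tagged particle. We also need a density statement related to the uniqueness theorems of [CPY, KOT]. Its proof uses smoothed conditional expectations, as in [GGM] for the Poisson measure. Section 5 describes the limits of states with small Dirichlet form, and Sections 6 and 7 contain the main theorems.

We do not treat $d=2$, or singular or attractive potentials. We also do not prove that $X_t/t$ converges for fixed $h$; our statements concern all of its limit points.

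## 2 Gibbs measures and the environment process

Throughout, $d\ge3$ and $z>0$ is arbitrary. The inverse temperature is absorbed into a potential satisfying the following condition.

**(A)** $\phi\in C^2(\mathbb R^d)$, $\phi(x)$ is a non-increasing function of $|x|$, $\phi(0)>0$, and $\phi(x)=0$ for $|x|\ge1$.

We write $B(R)$ for the ball of radius $R$ about $0$, and $Q_r=r+[-\frac12,\frac12)^d$ for $r\in\mathbb Z^d$. Put
$$\kappa(y)=e^{-\sqrt{1+|y|^2}},\qquad N(\gamma)=\sum_{y\in\gamma}\kappa(y).$$
Let $\Gamma$ be the space of configurations, multiple points allowed, with $N(\gamma)<\infty$. It is a Polish space under weak convergence of the finite measures $\sum_{y\in\gamma}\kappa(y)\varepsilon_y$. Set
$$W(y,\gamma)=\sum_{y'\in\gamma}\phi(y-y'),\qquad W_0(y,\gamma)=W(y,\gamma)+\phi(y),\qquad H(A)=\sum_{\{y,y'\}\subset A}\phi(y-y').$$

A probability measure $\nu$ on $\Gamma$ is a Gibbs measure if it satisfies the Georgii–Nguyen–Zessin identity [NZ]
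$$\int\sum_{y\in\gamma}u(y,\gamma\setminus y)\,\nu(d\gamma)=z\iint u(y,\gamma)e^{-W(y,\gamma)}\,dy\,\nu(d\gamma)\tag{2.1}$$
for all measurable $u\ge0$. The set $\mathcal G$ of translation invariant Gibbs measures is non-empty [Ru]. Since $\phi\ge0$, iterating (2.1) bounds the $n$th correlation function by $z^n$ (the Ruelle bound). Hence $N$ has all exponential moments.

The density of $\nu\in\mathcal G$ is $\rho(\nu)=z\int e^{-W(0,\cdot)}d\nu\in[ze^{-z\int\phi},z]$. Its Palm measure
$$\nu_0=\frac z{\rho(\nu)}\,e^{-W(0,\cdot)}\,\nu$$
satisfies (2.1) with $W_0$ in place of $W$. We write $\bar\nu=e^{W(0,\cdot)}\nu_0$, which is a multiple of $\nu$. By Hölder's inequality, $L^2(\nu_0)\subset L^{3/2}(\nu)$.

A bounded translation invariant function is a limit of spatial averages of local functions, so it is a.e. unaffected by the addition of a point. Consequently, the ergodic components of $\nu\in\mathcal G$ belong to $\mathcal G$. We call the ergodic elements of $\mathcal G$ *pure phases*.

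A *field* $\omega$ assigns to $\gamma$ a vector $\omega_0(\gamma)\in\mathbb R^d$, attached to the tagged particle, and vectors $\omega_y(\gamma)\in\mathbb R^d$, $y\in\gamma$. Put $\omega\cdot\omega'=\omega_0\cdot\omega_0'+\sum_y\omega_y\cdot\omega_y'$. Let $\mathcal H_\nu$ be the Hilbert space of fields with scalar product $\langle\omega,\omega'\rangle_\nu=\int\omega\cdot\omega'\,d\nu_0$. For $a\in\mathbb R^d$, let $\mathbf a$ be the field with $\mathbf a_0=a$ and $\mathbf a_y=0$.

Let $\mathcal C$ be the set of functions $F=g(\langle\varphi_1,\gamma\rangle,\dots,\langle\varphi_n,\gamma\rangle)$ with $g\in C_b^\infty$ and $\varphi_i\in C_0^\infty(\mathbb R^d)$. The field $\nabla F$ consists of the gradients $\nabla_yF$ in the positions of the points $y\in\gamma$, and of $\nabla_0F(\gamma)=\nabla_xF(\gamma-x)|_{x=0}$. The form $\mathcal E_\nu(F)=\|\nabla F\|_\nu^2$ is closable on $L^2(\nu_0)$ [FG]. We denote the domain of its closure by $D(\mathcal E_\nu)$ and its generator by $L$. With $b(\gamma)=\sum_{y\in\gamma}\nabla\phi(y)$, translation invariance of $\nu$ gives
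$$\int bF\,d\nu_0=-\int\nabla_0F\,d\nu_0,\qquad F\in D(\mathcal E_\nu).\tag{2.2}$$

Let $\mathcal N_\nu$ be the closure of $\nabla\mathcal C$ in $\mathcal H_\nu$, and let $J^a$ be the projection of $\mathbf a$ onto $\mathcal N_\nu^\perp$. The *self-diffusion matrix* is the symmetric matrix given by
$$a\cdot D(\nu)a=\inf_{G\in\mathcal C}\|\mathbf a+\nabla G\|_\nu^2=\|J^a\|_\nu^2,\qquad D(\nu)a=\int J_0^a\,d\nu_0.\tag{2.3}$$
The field $e^{W(0,\cdot)}\mathbf a$ is orthogonal to $\mathcal N_\nu$. Pairing it with $J^a$ and using the Ruelle bound, we get
$$\exp\Big(-z\int(e^\phi-1)\,dx\Big)|a|^2\le a\cdot D(\nu)a\le|a|^2.\tag{2.4}$$

A *test function* is a bounded continuous $u(\gamma)$ vanishing for large $N(\gamma)$, or a bounded continuous $u(y,\gamma)$ vanishing for large $|y|+N(\gamma)$. A *test field* is a field $K$ such that $K_0$ is bounded and continuous, and $K_y(\gamma\cup y)/\kappa(y)$ is a bounded continuous function of $(y,\gamma)$ vanishing for large $N(\gamma)$. For such a field $|K|^2$ is bounded and continuous. Test fields are dense in $\mathcal H_\nu$.

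Fix a smooth $\sigma$ with $1_{(-\infty,0]}\le\sigma\le1_{(-\infty,1)}$, and put $\sigma_n=\sigma(N-n)$. Let $\mathcal C_0$ be the span of the functions $G\sigma_n$, $G\in\mathcal C$. The derivatives of $\kappa$ are $O(\kappa)$, so $\nabla\mathcal C_0$ consists of test fields. It is dense in $\mathcal N_\nu$, and integration by parts gives $\mathcal C_0\subset D(L)$.

From now on we fix $\mu\in\mathcal G$ and write $\mathcal E=\mathcal E_\mu$. The equilibrium process is constructed in [FG] and [Os2]; see also [CFG]. We use it in the following form.

**Proposition 2.1.** *There is a process $(X_t,\gamma_t)_{t\ge0}$ with law $\mathbf P$, and a Brownian motion $\mathbf B$ in its filtration, such that:*

1. *$\gamma_t$ is the stationary $\mu_0$-symmetric diffusion associated with $\mathcal E$;*
2. *$X_t=\int_0^tb(\gamma_s)\,ds+\sqrt2\,\mathbf B_t$;*
3. *for $F\in D(L)$, the martingale $M^F_t=F(\gamma_t)-F(\gamma_0)-\int_0^tLF(\gamma_s)\,ds$ satisfies $d\langle M^F\rangle=2|\nabla F|^2dt$ and $d\langle M^F,\mathbf B\rangle=\sqrt2\,\nabla_0F\,dt$.*

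The last two statements express the martingale problem for $F\in\mathcal C$. They extend to $D(L)$ by continuity of $M^F$ in the form norm. The driven law $\mathbf P^h$ has density $\exp(h\cdot\mathbf B_t/\sqrt2-|h|^2t/4)$ with respect to $\mathbf P$ on the time interval $[0,t]$. By Girsanov's theorem it solves (1.1) in the frame of the tagged particle.

## 3 An a priori estimate

We begin with a Hardy type inequality.

**Lemma 3.1.** *Let $\mathbb H=\{u:u_1\ge0\}$. For $R>0$ and $g\in C^1_0(\mathbb R^d)$,*
$$\int_{\mathbb H\cap B(R)}g^2\,du\le C_R\int_{\mathbb H}(1+|u|)^{-1/2}|\nabla g|^2\,du .$$

*Proof.* Integrate $\nabla g$ along a ray from $u\in\mathbb H$ and average over the directions with positive first coordinate. This gives $|g(u)|\le C\int_{\mathbb H}|u-u'|^{1-d}|\nabla g(u')|\,du'$. On $|u'|\le2R$ use Young's inequality. On $|u'|>2R$ use the Cauchy–Schwarz inequality and $2(d-1)-\frac12>d$. ■

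**Proposition 3.1.** *There is a function $U\ge1$, non-decreasing under the addition of points, such that, for $\mu$-a.e. $\gamma$,*
$$|\gamma\cap Q_r|^2\le C\big(\log U(\gamma)+\log(2+|r|)\big),\qquad r\in\mathbb Z^d,\tag{3.1}$$
*and such that, for all $M\ge1$ and all $\psi\in\mathcal C$ with $\int\psi^2d\mu_0=1$,*
$$\int\min(U,M)\,\psi^2\,d\mu_0\le C\big(1+M\mathcal E(\psi)\big).\tag{3.2}$$

*Proof. Step 1: chains.* Almost surely the points of $\gamma$ have distinct first coordinates. We say that $y'$ is *ahead* of $y$ if its first coordinate is larger. A *chain* is a finite set $A=\{y_1,\dots,y_n\}\subset\gamma$, listed so that each point is ahead of the preceding one. Put $y_0=0$ and $\ell(A)=y_n$. Let $\pi(y)=c_0(1+|y|)^{-d-1}$, where $z\int\pi\,dy=\frac18$, and define
$$w(A)=e^{H(A)}\prod_{i=1}^n\pi(y_i-y_{i-1}),\qquad w(\varnothing)=1,\qquad U(\gamma)=\sum_{A\subset\gamma}w(A).$$
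By iterating (2.1), $\int U\,d\mu_0\le\sum_n8^{-n}$, so $U$ is a.s. finite.

Since $\phi\ge0$ and $\phi(0)>0$, any $n$ points of a unit cube have energy at least $cn^2-Cn$. Hence, if $A'$ consists of $n\ge1$ points of $Q_r$ which are ahead of all points of $A$, then
$$w(A\cup A')\ge w(A)\,e^{cn^2-Cn}\,(1+|r-\ell(A)|)^{-d-1}.\tag{3.3}$$
Taking $A=\varnothing$ gives (3.1).

Call $A$ *saturated* in $\gamma$ if $w(A\cup A')<4^{|A'|}w(A)$ for every non-empty chain $A'\subset\gamma$ ahead of all points of $A$. The set $A\cup A'$ and the number $|A'|$ determine $A$. Therefore the unsaturated chains have total weight at most $\sum_{j\ge1}4^{-j}U=U/3$.

Suppose that $A\ne\varnothing$ is saturated, with last point $y$, and let $\gamma^+$ be the set of points ahead of $y$. By (3.3), $|\gamma^+\cap Q_r|^2\le C\log(2+|r-y|)$, so
$$e^{W(u,\gamma^+)}\le C(1+|u-y|)^{1/2},\qquad u\in\mathbb R^d.\tag{3.4}$$

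*Step 2: removal of the last point.* Let $\Phi(s)=1/\max(s,M)$ and $T=\int U\Phi(U)\psi^2d\mu_0$. Thus $MT$ is the left side of (3.2). We bound $\frac23U$ by the weight of the saturated chains, separate the empty chain, and apply (2.1) to the last point of the others:
$$\tfrac23T\le\frac1M+\iint\psi(\gamma\cup y)^2\,k(y,\gamma)\,dy\,\mu_0(d\gamma).$$
Here $k(y,\gamma)=ze^{-W_0(y,\gamma)}\Phi(U(\gamma\cup y))\sum w(A)$, the sum being over the saturated chains of $\gamma\cup y$ with last point $y$.

Clearly $k\le ze^{-W_0}$. Moreover, the factor $e^{-W_0(y,\gamma)}$ compensates the energy which $y$ contributes to $w(A)$, and $\Phi$ is non-increasing. Hence
$$k(y,\gamma)\le\bar k(y,\gamma):=z\Phi(U(\gamma))\sum_{A\subset\gamma}w(A)\,\pi(y-\ell(A)),\qquad\int\bar k\,dy=\tfrac18U\Phi(U)\le\tfrac18 .$$
Fix $\gamma$ and put $g(y)=\psi(\gamma\cup y)-\psi(\gamma)$, a function in $C_0^\infty(\mathbb R^d)$. We claim that
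$$\int kg^2\,dy\le C\mathcal D(\gamma),\qquad\mathcal D(\gamma):=\int e^{-W_0(y,\gamma)}|\nabla g(y)|^2\,dy.\tag{3.5}$$
By (2.1), $z\int\mathcal D\,d\mu_0\le\mathcal E(\psi)$. Since $\psi(\gamma\cup y)^2\le2\psi(\gamma)^2+2g(y)^2$, the claim gives $\frac23T\le M^{-1}+\frac14T+C\mathcal E(\psi)$. This is (3.2).

*Step 3: proof of (3.5).* Let $k(y,\gamma)>0$, so that (3.4) holds, and let $e_1=(1,0,\dots,0)$. Moving $y$ in the direction $e_1$ increases its distance from every point of $\gamma\setminus\gamma^+$. By (A) and (3.4),
$$W_0(y+se_1,\gamma)\le W_0(y,\gamma)+C,\qquad0\le s\le2 .$$
Together with $k\le ze^{-W_0}$, this gives
$$\int k(y,\gamma)\big(g(y+2e_1)-g(y)\big)^2dy\le C\int\!\!\int_0^2e^{-W_0(y+se_1,\gamma)}|\nabla g(y+se_1)|^2\,ds\,dy\le C\mathcal D(\gamma).$$

Next, let $Q_r$ contain a point $y$ with $k(y,\gamma)>0$. The half-space $\{u_1\ge y_1+1\}$ contains $Q_r+2e_1$ and is out of the range of $\gamma\setminus\gamma^+$. On it, $e^{-W_0(u,\gamma)}\ge c(1+|u-y|)^{-1/2}$ by (3.4). Lemma 3.1 yields $\int_{Q_r}g(u+2e_1)^2du\le C\mathcal D(\gamma)$. Finally, the form of $\pi$ gives $\sum_r\sup_{Q_r}\bar k\le C\int\bar k\,dy\le C$. Summing over the cubes proves (3.5). ■

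By (3.1), $N\le C(1+\sqrt{\log U})$. Hence (3.2) implies
$$\int_{\{U>M\}}\psi^2d\mu_0\le C\big(M^{-1}+\mathcal E(\psi)\big),\qquad\int_{\{N\ge j\}}\psi^2d\mu_0\le C\big(e^{-cj^2}+\mathcal E(\psi)\big).\tag{3.6}$$

## 4 Weak gradients and closed fields

In this section $\nu\in\mathcal G$, and $\eta\in C_0^\infty(B(1))$ is a fixed probability density.

### 4.1 Weak gradients

We say that $F\in L^2(\nu_0)$ has the *weak gradient* $\omega\in\mathcal H_\nu$ if, for a.e. $\gamma$, the functions $x\mapsto F(\gamma-x)$ and $y\mapsto F(\gamma\cup y)$ belong to $W^{1,1}_{\rm loc}(\mathbb R^d)$, with gradients $\omega_0(\gamma-x)$ and $\omega_y(\gamma\cup y)$. By (2.1) and Hölder's inequality, convergence in $L^2(\nu_0)$ and in $\mathcal H_\nu$ implies convergence of these four functions in $L^1_{\rm loc}$, in the mean over $\gamma$. Hence every $F\in D(\mathcal E_\nu)$ has the weak gradient $\nabla F$.

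**Proposition 4.1.** *A bounded function $F$ with a weak gradient $\omega\in\mathcal H_\nu$ belongs to $D(\mathcal E_\nu)$. In particular, $\omega\in\mathcal N_\nu$.*

*Proof. Step 1: local functions.* Suppose that $F$ depends only on $\gamma\cap\Lambda$, where $\Lambda$ is a closed cube. Take a larger open cube $\Lambda'$ and $\varphi\in C_0^\infty(\mathbb R^d)$ with $\varphi\ge1_{\Lambda'}$. Put $s_n=\sigma(\langle\varphi,\gamma\rangle-n)$. The functions $s_nF$ converge to $F$ together with their weak gradients, so it suffices to treat $s_nF$.

By Möbius inversion, $s_nF=s_n\sum_{\xi\subset\gamma,\,|\xi|\le n}g(\xi)$, where $g(\xi)=\sum_{\xi'\subset\xi}(-1)^{|\xi\setminus\xi'|}F(\xi')$. On $k$-point sets, $g$ belongs to $H^1(\mathbb R^{dk})$ and is supported in $\Lambda^k$. Approximate it in $H^1$ by symmetric finite sums of products of functions from $C_0^\infty(\Lambda')$. The corresponding sums over $\xi$ are polynomials in linear statistics, and these statistics are bounded on $\{s_n\neq0\}$. We thus obtain elements of $\mathcal C$. By the Ruelle bound they are Cauchy in the form norm and converge to $s_nF$.

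*Step 2: partial observation.* Let $(x,\gamma)$ have law proportional to $1_{B(1)}(x)e^{-W(x,\gamma)}dx\,\nu(d\gamma)$. Then $\gamma-x$ is independent of $x$ and has law $\nu_0$. Give the points of $\gamma$ independent marks, uniform in $[0,1]$. Denote the expectation by $\mathbb E$, and put $\tilde F(x,\gamma)=F(\gamma-x)$.

Fix $\beta\in C_0^\infty(\mathbb R^d)$ with $1_{Q_0}\le\beta\le1$. For a finite set $S\subset\mathbb Z^d$ whose cubes cover $B(2)$, let $\chi=1-\prod_{r\in S}(1-\beta(\cdot-r))$. Non-negative functions with bounded second derivatives satisfy $|\nabla f|^2\le Cf$. Hence, uniformly in $S$,
$$|\nabla\chi|^2\le C(1-\chi),\qquad|\nabla\phi|^2\le C\phi.\tag{4.1}$$

Let $\xi$ be the set of points $y$ with mark at most $\chi(y)$, and let $\zeta=\gamma\setminus\xi$. Let $\mathcal F_S$ be generated by $x$, $\xi$ and the marks of $\xi$. These $\sigma$-algebras increase with $S$. By iterating (2.1), the conditional law of $\zeta$ given $\mathcal F_S$ is
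$$p_\xi(d\zeta)=Z(\xi)^{-1}\prod_{y\in\zeta}\big[(1-\chi(y))e^{-W(y,\xi)}\big]\,\nu(d\zeta).$$
We use this formula for all finite $\xi$, and set
$$F_S(x,\xi)=\int\tilde F(x,\xi\cup\zeta)\,p_\xi(d\zeta),\qquad\delta(y)=F_S(x,\xi\cup y)-F_S(x,\xi).$$
Thus $F_S=\mathbb E[\tilde F\mid\mathcal F_S]$. Put $\varrho(y)=z\int e^{-W(y,\xi\cup\zeta)}p_\xi(d\zeta)\le ze^{-W(y,\xi)}$. Another application of (2.1) gives
$$\int\langle g,\zeta\rangle\,u(\zeta)\,p_\xi(d\zeta)=\int g(y)(1-\chi(y))\varrho(y)\int u(\zeta\cup y)\,p_{\xi\cup y}(d\zeta)\,dy.\tag{4.2}$$
In particular,
$$\operatorname{Cov}_{p_\xi}\big(\tilde F,\langle g,\zeta\rangle\big)=\int g\,(1-\chi)\,\varrho\,\delta\,dy.\tag{4.3}$$

If $g$ is supported in $Q_r$, then $\langle g,\zeta\rangle^2\le|\zeta\cap Q_r|\langle g^2,\zeta\rangle$. So (4.2) bounds the second moment of $\langle g,\zeta\rangle$ by $(1+z)\int g^2(1-\chi)\varrho\,dy$. Take $g=\delta1_{Q_r}$. Then $\langle g,\zeta\rangle$ is $\mathcal F_{S\cup r}$-measurable, so $\tilde F$ may be replaced by $F_{S\cup r}$ in (4.3). The Cauchy–Schwarz inequality gives
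$$\mathbb E\int_{Q_r}(1-\chi)\,\varrho\,\delta^2dy\le(1+z)\Delta_r(S),\qquad\Delta_r(S):=\mathbb EF_{S\cup r}^2-\mathbb EF_S^2.\tag{4.4}$$

*Step 3: the energy estimate.* Let $K_S(x,\gamma)$ be the average of $F_S(x,\xi)$ over the marks. This is a bounded local function. Denoting that average by $\mathbb E^\gamma$, we have
$$\nabla_yK_S(x,\gamma\cup y)=\mathbb E^\gamma\big[\delta(y)\nabla\chi(y)+\chi(y)\nabla_yF_S(x,\xi\cup y)\big].$$
By Jensen's inequality and (2.1),
$$\mathbb E\sum_{y\in\gamma}|\nabla_yK_S|^2\le2\,\mathbb E\int|\nabla\chi|^2\varrho\,\delta^2dy+2\,\mathbb E\sum_{y\in\xi}|\nabla_yF_S|^2 .$$
Differentiating under $p_\xi$ and using (4.3), we get, for $y\in\xi$,
$$\nabla_yF_S=\int\nabla_y\tilde F\,dp_\xi-\int\nabla\phi(y-y')\,\big((1-\chi)\varrho\,\delta\big)(y')\,dy'.$$
By (4.1), $\varrho(y')\sum_{y\in\xi}|\nabla\phi(y-y')|^2\le CW(y',\xi)e^{-W(y',\xi)}\le C$. Hence the squares of the last integrals, summed over $y\in\xi$, are at most $C\int_{\operatorname{supp}\chi+B(1)}(1-\chi)\varrho\,\delta^2dy'$.

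Let $\partial S$ be the set of $r\notin S$ for which $Q_r$ meets $\operatorname{supp}\chi+B(1)$. The law $p_\xi$ does not depend on $x$, so $\nabla_xK_S$ is a conditional average of $\nabla_x\tilde F$. With (4.1) and (4.4) we obtain
$$\mathbb E\Big[|\nabla_xK_S|^2+\sum_{y\in\gamma}|\nabla_yK_S|^2\Big]\le C\|\omega\|_\nu^2+C\sum_{r\in\partial S}\Delta_r(S).\tag{4.5}$$

*Step 4: choice of $S$.* Every finite $S_0$ is contained in a finite $S$ for which the last sum is at most $1$. Otherwise, since $|\partial S|\le C|S|$, we could add sites one at a time, increasing $\mathbb EF_S^2$ by at least $c/(|S_0|+j)$ at step $j$. The harmonic series diverges, while $F$ is bounded, so this is impossible.

Let $S_0\uparrow\mathbb Z^d$ and choose $S$ in this way. By martingale convergence, $K_S\to\tilde F$ in $L^2$. Put $G_S(\gamma)=\int\eta(x)K_S(x,\gamma+x)\,dx$. Then $G_S$ is bounded and local, and $G_S\to F$ in $L^2(\nu_0)$. Its weak gradient has the components
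$$\int(K_S\nabla\eta+\eta\nabla_xK_S)(x,\gamma+x)\,dx,\qquad\int\eta(x)\nabla_{y+x}K_S(x,\gamma+x)\,dx.$$
By Step 1 and (4.5), the functions $G_S$ are bounded in $D(\mathcal E_\nu)$. Hence $F\in D(\mathcal E_\nu)$ [MR, Chap. I, Lemma 2.12]. ■

### 4.2 Closed fields

For $\omega\in\mathcal H_\nu$ and $a\in\mathbb R^d$ put $F_a(\gamma)=\int_0^1a\cdot\omega_0(\gamma-sa)\,ds$. We call $\omega$ *closed* if, for all $a,x\in\mathbb R^d$ and a.e. $\gamma$, the following hold.

**(C1)** $F_{a+x}(\gamma)=F_x(\gamma)+F_a(\gamma-x)$.

**(C2)** The function $y\mapsto F_a(\gamma\cup y)$ has the weak gradient $\omega_{y-a}((\gamma\cup y)-a)-\omega_y(\gamma\cup y)$.

Constant fields are closed. By continuity of translations in $L^{3/2}(\nu)$ and in $L^1_{\rm loc}(dy\otimes\nu)$, it suffices to check rational $a$ and $x$. Therefore a closed field is also closed with respect to almost every ergodic component of $\nu$.

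**Proposition 4.2.** *Let $\nu$ be a pure phase, let $\omega\in\mathcal H_\nu$ be closed, and let $c=\int\omega_0\,d\nu$. Then $\omega-\mathbf c\in\mathcal N_\nu$.*

*Proof.* We may assume $c=0$. By the mean ergodic theorem, $F_{Ra}/R$ converges in $L^1(\nu)$ as $R\to\infty$, and the limit has mean zero. By (C1),
$$F_{Ra}(\gamma-x)-F_{Ra}(\gamma)=F_x(\gamma-Ra)-F_x(\gamma),$$
so the limit is translation invariant. Hence
$$F_{Ra}/R\to0\quad\text{in }L^1(\nu),\qquad a\in\mathbb R^d.\tag{4.6}$$

Put $\eta_R(a)=R^{-d}\eta(a/R)$ and define the bounded function
$$K_R(\gamma)=-R\int\eta_R(a)\,e^{-W(a,\gamma)}\tanh\big(F_a(\gamma)/R\big)\,da.$$
By (C1), $x\mapsto F_x(\gamma)$ has the weak gradient $\omega_0(\gamma-x)$, and
$$K_R(\gamma-x)=-R\int\eta_R(a-x)\,e^{-W(a,\gamma)}\tanh\big((F_a(\gamma)-F_x(\gamma))/R\big)\,da.$$
The chain rule and (C2) show that $K_R$ has the weak gradient
$$\nabla_0K_R=m_R\,\omega_0+I^0,\qquad\nabla_yK_R=m_R\,\omega_y+I^1_y-I^2_y,$$
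where
$$\begin{aligned}
m_R&=\int\eta_R(a)\,e^{-W(a,\gamma)}\tanh'(F_a/R)\,da,\\
I^0&=\int\nabla\eta(a)\,e^{-W(Ra,\gamma)}\tanh(F_{Ra}/R)\,da,\\
I^1_y&=R\int\eta_R(a)\,\nabla\phi(y-a)\,e^{-W(a,\gamma)}\tanh(F_a/R)\,da,\\
I^2_y&=\int\eta_R(a)\,e^{-W(a,\gamma)}\tanh'(F_a/R)\,\omega_{y-a}(\gamma-a)\,da.
\end{aligned}$$

By (4.6) and the ergodic theorem, $m_R\to\rho(\nu)/z$ and $I^0\to0$, boundedly and in probability. The term $I^1_y$ is $O(R^{1-d})$ and vanishes for $|y|>R+1$. Hence $\int\sum_y|I_y^1|^2d\nu\le CR^{2-d}\to0$.

Finally, let $u(y,\gamma)=e^{-W(0,\gamma)}|\omega_y(\gamma)|$. It has finite norm $(\int\sum_{y\in\gamma}u^2d\nu)^{1/2}$, and
$$|I^2_y|\le A_Ru(y,\gamma):=\int\eta_R(a)\,u(y-a,\gamma-a)\,da.$$
The operator $A_R$ is an average of isometries for this norm. If $u$ is bounded and has bounded support in $y$, then $\|A_Ru\|^2\le CR^{-d}$. By density, $A_Ru\to0$ for every $u$.

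Since $\nu_0\le C\nu$, we conclude that $\nabla K_R\in\mathcal H_\nu$ and $\nabla K_R\to(\rho(\nu)/z)\,\omega$. By Proposition 4.1, $\omega\in\mathcal N_\nu$. ■

## 5 States with small Dirichlet form

**Proposition 5.1.** *Let $\lambda_n\downarrow0$, and let $\psi_n\in D(\mathcal E)$ satisfy $\int\psi_n^2d\mu_0=1$ and $\mathcal E(\psi_n)=O(\lambda_n^2)$. Put $f_n=\psi_n^2$ and $\nabla f_n=2\psi_n\nabla\psi_n$. Then there are $\nu\in\mathcal G$ and $\omega\in\mathcal H_\nu$ such that, along a subsequence:*

1. *$f_n\mu_0\to\nu_0$ weakly;*
2. *$\lambda_n^{-1}\int K\cdot\nabla f_n\,d\mu_0\to\langle K,\omega\rangle_\nu$ for every test field $K$, and $\|\omega\|_\nu\le2\limsup\lambda_n^{-1}\mathcal E(\psi_n)^{1/2}$;*
3. *$\omega$ is closed and $\int\omega_0\,d\nu=0$.*

*Proof.* After an approximation within $\lambda_n^2$ in the form norm, we may assume $\psi_n\in\mathcal C$.

*Step 1: the limit measure.* By (3.1) and (3.6), the measures $f_n\mu_0$ are tight. Let $\tau$ be a limit point, and let $u(y,\gamma)$ be a test function supported in $y\in B(R)$. By (2.1),
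$$\int\sum_{y\in\gamma}u(y,\gamma\setminus y)\,f_n\,d\mu_0=z\iint u(y,\gamma)\,e^{-W_0(y,\gamma)}f_n(\gamma\cup y)\,dy\,d\mu_0.$$
We claim that $f_n(\gamma\cup y)$ can be replaced by $f_n(\gamma)$ with an error $o(1)$.

On $\{U\le M\}$, (3.1) gives $e^{-W_0(y,\gamma)}\ge c_M(1+|y|)^{-1/2}$. So Lemma 3.1 yields
$$\int_{\{U\le M\}}\int_{B(R)}\big(\psi_n(\gamma\cup y)-\psi_n(\gamma)\big)^2dy\,d\mu_0\le C_{M,R}\,\mathcal E(\psi_n)\to0.$$
The set $\{U>M\}$ contributes at most $C(M^{-1}+\lambda_n^2)$, both before and after the replacement. This follows from (3.6), using (2.1) and $U(\gamma\cup y)\ge U(\gamma)$ in the first case. The claim follows.

Thus $\tau$ satisfies (2.1) with $W_0$ in place of $W$. In particular it obeys the Ruelle bound. Hence $\bar\tau=e^{W(0,\cdot)}\tau$ is finite and satisfies (2.1).

Let $\delta_af(\gamma)=f(\gamma-a)-f(\gamma)$. For a test function $u(\gamma)$, put $u_a(\gamma)=\int_0^1u(\gamma+sa)\,ds$, which is again a test function. Translation invariance of $\bar\mu$ gives
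$$\int\big(u(\gamma+a)-u(\gamma)\big)f_n\,d\bar\mu=\int u\,\delta_af_n\,d\bar\mu=\int u_a\,a\cdot\nabla_0f_n\,d\bar\mu.\tag{5.1}$$
Since $e^{W(0,\cdot)}u_a$ is bounded, the right side is $O(\lambda_n)$. So $\bar\tau$ is translation invariant, and $\tau=\nu_0$ for some $\nu\in\mathcal G$.

*Step 2: the limit field.* For a test field $K$,
$$\Big|\int K\cdot\nabla f_n\,d\mu_0\Big|\le2\,\mathcal E(\psi_n)^{1/2}\Big(\int|K|^2f_n\,d\mu_0\Big)^{1/2},$$
and the last factor tends to $\|K\|_\nu$. A diagonal argument and the Riesz theorem give statement 2.

*Step 3: closedness.* Both $\bar\mu$ and $\bar\nu$ are translation invariant and satisfy (2.1). Therefore statement 2 and (5.1) imply, for test functions $u$,
$$\lambda_n^{-1}\int u\,\delta_af_n\,d\bar\mu\to\int uF_a\,d\bar\nu,$$
$$\lambda_n^{-1}\iint u(y,\gamma)\,\delta_af_n(\gamma\cup y)\,dy\,d\bar\mu\to\iint u(y,\gamma)F_a(\gamma\cup y)\,dy\,d\bar\nu,$$
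$$\lambda_n^{-1}\iint u(y,\gamma)\,\nabla_yf_n(\gamma\cup y)\,dy\,d\bar\mu\to\iint u(y,\gamma)\,\omega_y(\gamma\cup y)\,dy\,d\bar\nu.$$
The identities (C1) and (C2) hold for $\delta_af_n$ and $\nabla f_n$ in place of $F_a$ and $\omega$. Integrate the first against $u(\gamma)$. Integrate the second against $u(\gamma)g(y)$, $g\in C_0^\infty(\mathbb R^d)$, moving the derivative onto $g$. Passing to the limit shows that $\omega$ is closed.

*Step 4: the mean.* Let $m=\lfloor(\log\lambda_n^{-1})^{3/4}\rfloor$. Then $e^{Cm}=\lambda_n^{-o(1)}$, and $e^{-cm^2}\le\lambda_n^2$ for large $n$. We have $W(0,\cdot)\le CN$ and $|\nabla_0N|\le N$. By translation invariance and (3.6),
$$\Big|\int\sigma_m\nabla_0f_n\,d\bar\mu\Big|=\Big|\int f_n\nabla_0\sigma_m\,d\bar\mu\Big|\le Ce^{Cm}\big(e^{-cm^2}+\lambda_n^2\big)=o(\lambda_n).$$
For fixed $k<m$, the Cauchy–Schwarz inequality and (3.6) give
$$\Big|\int(\sigma_m-\sigma_k)\nabla_0f_n\,d\bar\mu\Big|^2\le C\lambda_n^2\int_{\{k\le N<m+1\}}e^{2W(0,\cdot)}f_n\,d\mu_0\le C\lambda_n^2\sum_{j=k}^me^{Cj}\big(e^{-cj^2}+\lambda_n^2\big).$$
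Letting $n\to\infty$, we obtain $|\int\sigma_k\omega_0\,d\bar\nu|^2\le C\sum_{j\ge k}e^{Cj-cj^2}$. Now let $k\to\infty$. ■

## 6 The mobility at arbitrary activity

Let $\rho_-$ and $\rho_+$ be the infimum and the supremum of $\rho(\nu)$ over the pure phases. Let $D_-$ and $D_+$ be the infimum and the supremum of the eigenvalues of $D(\nu)$ over the pure phases. By Section 2, $\rho_->0$ and $D_->0$.

**Theorem 6.1.** *Let $d\ge3$, let $\phi$ satisfy* (A), *let $z>0$, and let $\mu\in\mathcal G$. Suppose that $0\ne h_n\to0$, $h_n/|h_n|\to\hat h$, and $t_n|h_n|\to\infty$. Then the sequence*
$$v_n=\frac{\mathbf E^{h_n}X_{t_n}}{t_n|h_n|}$$
*is bounded, and each of its limit points $v$ satisfies*
$$\frac{\rho_-}{\rho_+}D_-\le v\cdot\hat h\le|v|\le D_+.$$
*If all pure phases have the same density and the same self-diffusion matrix $D$, then $v_n\to D\hat h$. In particular, the Einstein relation* (1.2) *holds.*

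**Remark 6.1.** The density of a pure phase is a subgradient of the pressure as a function of $\log z$ [Ge]. Hence $\rho_-=\rho_+$ for all but countably many $z$. The last hypothesis of the theorem holds whenever $\mathcal G$ is a single point. This is known for $z<e/\int(1-e^{-\phi})\,dx$ [MP]. The hypothesis also allows symmetry breaking. For example, it holds if the pure phases are the rotations of one phase with cubic symmetry, since $D$ is then scalar.

*Proof of Theorem 6.1. Step 1: entropy production.* Let $f_t$ be the $\mu_0$-density of $\gamma_t$ under $\mathbf P^h$. The Girsanov density is square integrable, so $f_t$ is bounded in $L^2(\mu_0)$, locally in $t$. By Proposition 2.1,
$$\frac d{dt}\int Ff_t\,d\mu_0=\int(LF+h\cdot\nabla_0F)f_t\,d\mu_0,\qquad F\in D(L).$$
The operator $L+h\cdot\nabla_0$ on $D(L)$ is associated with a closed sectorial form on $D(\mathcal E)$. By duality, $f_t$ is the image of $1$ under the adjoint semigroup. Thus $f\in L^2_{\rm loc}([0,\infty);D(\mathcal E))$, and
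$$\int G\,\partial_tf_t\,d\mu_0=\int\nabla G\cdot(\mathbf hf_t-\nabla f_t)\,d\mu_0,\qquad G\in D(\mathcal E).\tag{6.1}$$

Take $G=\log(f_t+\epsilon)$ and integrate over $[0,T]$. By Jensen's inequality, $\int(f_t+\epsilon)\log(f_t+\epsilon)\,d\mu_0$ is smallest at $t=0$. Let $\epsilon\to0$, and use the convexity of $f\mapsto\int|\nabla f|^2/f\,d\mu_0$. For the time average $\bar f=T^{-1}\int_0^Tf_t\,dt$, we get
$$\int\frac{|\nabla\bar f|^2}{\bar f}\,d\mu_0\le\int h\cdot\nabla_0\bar f\,d\mu_0.$$
Hence $\sqrt{\bar f}\in D(\mathcal E)$ and $4\mathcal E(\sqrt{\bar f})\le|h|^2$.

Define the current $j=\mathbf h\bar f-\nabla\bar f$. By (2.2), the last inequality, and (6.1), respectively,
$$\frac{\mathbf E^hX_T}T=\int j_0\,d\mu_0,\qquad\int\frac{|j|^2}{\bar f}\,d\mu_0\le h\cdot\int j_0\,d\mu_0,\qquad\Big|\int j\cdot\nabla G\,d\mu_0\Big|\le\frac{2\|G\|_\infty}T\tag{6.2}$$
for $G\in\mathcal C_0$. In particular, $|v_n|\le1$.

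*Step 2: the limiting current.* Pass to a subsequence along which $v_n\to v$. Apply Proposition 5.1 with $\lambda_n=|h_n|$ to the square roots of the time averages. Put $J=\hat{\mathbf h}-\omega$. For every test field $K$, the currents $j^{(n)}$ satisfy $\lambda_n^{-1}\int K\cdot j^{(n)}d\mu_0\to\langle K,J\rangle_\nu$. Therefore (6.2), the Cauchy–Schwarz inequality and $t_n\lambda_n\to\infty$ give
$$v=\int J_0\,d\nu_0,\qquad\|J\|_\nu^2\le v\cdot\hat h,\qquad J\perp\mathcal N_\nu.\tag{6.3}$$

*Step 3: decomposition into pure phases.* Write $\nu=\int\nu'\,m(d\nu')$ for the ergodic decomposition. Then $\nu_0=\int\nu_0'\,m_0(d\nu')$, where $dm_0/dm=\rho(\nu')/\rho(\nu)\ge\rho_-/\rho_+$.

If $A$ is translation invariant and $G\in\mathcal C$, then $1_AG$ has the weak gradient $1_A\nabla G$. By Proposition 4.1 and (6.3), $\langle J,1_A\nabla G\rangle_\nu=0$. By the Ruelle bound, one countable subset of $\nabla\mathcal C$ is dense in all the spaces $\mathcal N_{\nu'}$. Hence $J\perp\mathcal N_{\nu'}$ for $m$-a.e. $\nu'$.

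Put $u=u(\nu')=\hat h-\int\omega_0\,d\nu'$. By Proposition 4.2, $J-\mathbf u\in\mathcal N_{\nu'}$. So $J$ coincides in $\mathcal H_{\nu'}$ with the projection $J^u$. From (2.3), (6.3) and $\int\omega_0\,d\nu=0$, we obtain
$$v=\int D(\nu')u\,dm_0,\qquad\int u\cdot D(\nu')u\,dm_0\le v\cdot\hat h,\qquad\int u\,dm=\hat h.$$
Consequently,
$$v\cdot\hat h\ge D_-\frac{\rho_-}{\rho_+}\int|u|^2dm\ge\frac{\rho_-}{\rho_+}D_-,\qquad|v|^2\le\int|D(\nu')u|^2dm_0\le D_+\,v\cdot\hat h.$$
If $\rho(\nu')$ and $D(\nu')$ are constant, then $m_0=m$ and $v=D\hat h$. ■

## 7 Exponential estimates in the one-phase region

In this section we assume that $\mathcal G=\{\mu\}$, and we write $D=D(\mu)$.

**Theorem 7.1.** *Let $d\ge3$, let $\phi$ satisfy* (A), *and let $\mathcal G=\{\mu\}$. For every $\epsilon>0$ there are $\lambda_0>0$ and $C_\epsilon<\infty$ such that*
$$\Big|\log\mathbf E^he^{\theta\cdot X_t}-t\,\theta\cdot D(\theta+h)\Big|\le\epsilon t\,(|\theta|^2+|h|^2)+C_\epsilon|\theta|$$
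*for all $t\ge0$ and all $\theta,h\in\mathbb R^d$ with $|\theta|^2+|h|^2\le\lambda_0^2$.*

**Corollary 7.1.** *Let the conditions of Theorem 7.1 hold.*

1. *For every $\epsilon>0$ and all sufficiently small $h\neq0$,*
$$\limsup_{t\to\infty}\Big|\frac{X_t}t-Dh\Big|\le\epsilon|h|\qquad\mathbf P^h\text{-a.s.}$$
2. *Let $\sqrt t\ll a_t\ll t$ and $h\in\mathbb R^d$. Under $\mathbf P^{ha_t/t}$, the variables $X_t/a_t$ satisfy the large deviation principle with speed $a_t^2/t$ and rate function $\frac14(x-Dh)\cdot D^{-1}(x-Dh)$.*

*Proof of Theorem 7.1.* For $V\in L^1(\mu_0)$, we use the Feynman–Kac bound
$$\log\mathbf E\exp\int_0^tV(\gamma_s)\,ds\le t\Lambda(V),\qquad\Lambda(V)=\sup\Big\{\int V\psi^2d\mu_0-\mathcal E(\psi):\psi\in\mathcal C,\ \int\psi^2d\mu_0=1\Big\}.\tag{7.1}$$
If $V$ is bounded above, this follows from the spectral theorem for the perturbed form [FOT, Sect. 6.1]. Indeed, $\mathcal C$ is a core for that form, by truncation and bounded approximation. The general case follows by monotone convergence.

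*Step 1: a spectral estimate.* Fix $q\ge2$. Choose $G=(G_1,\dots,G_d)$ with $G_i\in\mathcal C_0$, such that the test fields $K^a=\mathbf a+\nabla(a\cdot G)$ satisfy $\|K^a-J^a\|_\mu\le|a|/q$ for all $a$. Put $V=b+LG$. By (2.2),
$$\int(a\cdot V)\,\psi^2d\mu_0=-\int K^a\cdot\nabla(\psi^2)\,d\mu_0,\qquad\psi\in\mathcal C.\tag{7.2}$$
We claim that, if $\lambda_n\downarrow0$, $a_n\to a$, and bounded continuous functions $Q_n$ converge uniformly to $Q$, then
$$\limsup_{n\to\infty}\lambda_n^{-2}\Lambda\big(\lambda_na_n\cdot V+\lambda_n^2Q_n\big)\le\int Q\,d\mu_0+|a|^2/q^2.\tag{7.3}$$

Let $\psi_n$ attain the supremum within $\lambda_n^3$. The right side of (7.2) is at most $C|a|\mathcal E(\psi)^{1/2}$ in absolute value. Comparison with $\psi=1$ therefore gives $\mathcal E(\psi_n)=O(\lambda_n^2)$. Along a subsequence realizing the upper limit, we may assume that $\lambda_n^{-2}\mathcal E(\psi_n)\to s^2$ and that Proposition 5.1 applies. Then $\nu=\mu$ is a pure phase and $\|\omega\|_\mu\le2s$. By Proposition 4.2, $\omega\in\mathcal N_\mu$, so $\omega\perp J^a$. The left side of (7.3) equals
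$$\int Q\,d\mu_0-\langle K^a-J^a,\omega\rangle_\mu-s^2\le\int Q\,d\mu_0+2s|a|/q-s^2,$$
which proves (7.3).

*Step 2: the martingale decomposition.* Put $\lambda^2=|\theta|^2+|h|^2$. Consider the martingale
$$Z_t=\theta\cdot(\sqrt2\,\mathbf B_t+M_t^G)+h\cdot\mathbf B_t/\sqrt2 .$$
Its bracket is $2\int_0^tS(\gamma_s)\,ds$, where $S=|K^\theta+\mathbf h/2|^2$ is bounded and continuous. Let $\operatorname{Exp}(Z)=\exp(Z_t-\frac12\langle Z\rangle_t)$, and put
$$R=\theta\cdot V+S-|h|^2/4-\theta\cdot D(\theta+h),\qquad Y=\operatorname{Exp}(Z)\exp\int_0^tR(\gamma_s)\,ds.$$
By Proposition 2.1 and the definition of $\mathbf P^h$,
$$\big|\log\mathbf E^he^{\theta\cdot X_t}-t\,\theta\cdot D(\theta+h)-\log\mathbf EY\big|\le2\|G\|_\infty|\theta|.$$
By (2.3) and the choice of $G$,
$$\int S\,d\mu_0\le3\lambda^2,\qquad\Big|\int(R-\theta\cdot V)\,d\mu_0\Big|\le2\lambda^2/q.$$
Let $p=q/(q-1)\le2$. The vector $(\theta,h)/\lambda$ ranges over a compact set. Hence (7.3) gives, for all sufficiently small $\lambda$,
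$$\Lambda(pS+qR)\le10\lambda^2,\qquad\Lambda\big((S-qR)/p\big)\le10\lambda^2.\tag{7.4}$$

*Step 3: conclusion.* We have the identities
$$Y=\operatorname{Exp}(pZ)^{1/p}\exp\Big(\frac1q\int_0^t(pS+qR)\,ds\Big),\qquad\operatorname{Exp}(Z/p)=Y^{1/p}\exp\Big(\frac1q\int_0^t\frac{S-qR}p\,ds\Big).$$
The exponential martingales have mean one, because $S$ is bounded. Hölder's inequality, (7.1) and (7.4) give
$$-20\lambda^2t/q\le\log\mathbf EY\le10\lambda^2t/q.$$
It remains to take $q\ge20/\epsilon$. ■

*Proof of Corollary 7.1.* Let $\epsilon<1$, and apply Theorem 7.1 with $\theta$ equal to $\pm\sqrt\epsilon|h|$ times the $i$th coordinate vector. By Chebyshev's inequality and (2.4), for small $h$,
$$\mathbf P^h\big(|(X_t-tDh)_i|\ge4\sqrt\epsilon\,|h|\,t\big)\le Ce^{-\epsilon|h|^2t}.$$
The Borel–Cantelli lemma gives the first statement along integer times, since $\epsilon$ is arbitrary.

Under $\mathbf P$, the variables $\sup_{n\le t\le n+1}|X_t-X_n|$ have all exponential moments, uniformly in $n$. The Girsanov density on $[0,n+1]$ has $L^2$ norm $e^{|h|^2(n+1)/4}$. By the Cauchy–Schwarz inequality and the Borel–Cantelli lemma, these variables are $o(n)$, $\mathbf P^h$-a.s. This proves the first statement.

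For the second, Theorem 7.1 gives
$$\frac t{a_t^2}\log\mathbf E^{ha_t/t}\exp\Big(\frac{a_t}t\,\theta\cdot X_t\Big)\to\theta\cdot D(\theta+h),\qquad\theta\in\mathbb R^d.$$
The Gärtner–Ellis theorem completes the proof. ■

## References

[BX] A. Bou-Rabee, R. Xu, Quantitative Einstein relation for reversible diffusions in a random environment, arXiv:2605.26082.

[CFG] F. Conrad, T. Fattler, M. Grothaus, An invariance principle for the tagged particle process in continuum with singular interaction potential, arXiv:1107.2016.

[CPY] V. Choi, Y. M. Park, H. J. Yoo, Dirichlet forms and Dirichlet operators for infinite particle systems: essential self-adjointness, *J. Math. Phys.* 39 (1998).

[DFGW] A. De Masi, P. A. Ferrari, S. Goldstein, W. D. Wick, An invariance principle for reversible Markov processes. Applications to random motions in random environments, *J. Stat. Phys.* 55 (1989).

[FG] T. Fattler, M. Grothaus, Tagged particle process in continuum with singular interactions, arXiv:0804.4868.

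[FOT] M. Fukushima, Y. Oshima, M. Takeda, *Dirichlet Forms and Symmetric Markov Processes*, de Gruyter, 1994.

[Ge] H.-O. Georgii, The equivalence of ensembles for classical systems of particles, *J. Stat. Phys.* 80 (1995).

[GGM] A. Giunti, C. Gu, J.-C. Mourrat, Quantitative homogenization of interacting particle systems, *Ann. Probab.* 50 (2022).

[GMP] N. Gantert, P. Mathieu, A. Piatnitski, Einstein relation for reversible diffusions in a random environment, *Comm. Pure Appl. Math.* 65 (2012).

[GP] M. Z. Guo, G. Papanicolaou, Self-diffusion of interacting Brownian particles, in *Probabilistic Methods in Mathematical Physics*, Academic Press, 1987.

[KLR] Yu. Kondratiev, E. Lytvynov, M. Röckner, Infinite interacting diffusion particles I: Equilibrium process and its scaling limit, *Forum Math.* 18 (2006).

[KO] T. Komorowski, S. Olla, On mobility and Einstein relation for tracers in time-mixing random environments, *J. Stat. Phys.* 118 (2005).

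[KOT] Y. Kawamoto, H. Osada, H. Tanemura, Uniqueness of Dirichlet forms related to infinite systems of interacting Brownian motions, arXiv:1711.07796.

[La] R. Lang, Unendlich-dimensionale Wienerprozesse mit Wechselwirkung I, II, *Z. Wahrsch. verw. Gebiete* 38, 39 (1977).

[Lo1] M. Loulakis, Einstein relation for a tagged particle in simple exclusion processes, *Comm. Math. Phys.* 229 (2002).

[Lo2] M. Loulakis, Mobility and Einstein relation for a tagged particle in asymmetric mean zero random walk with simple exclusion, *Ann. Inst. H. Poincaré Probab. Statist.* 41 (2005).

[LOV] C. Landim, S. Olla, S. R. S. Varadhan, Finite-dimensional approximation of the self-diffusion coefficient for the exclusion process, *Ann. Probab.* 30 (2002).

[LR] J. L. Lebowitz, H. Rost, The Einstein relation for the displacement of a test particle in a random environment, *Stochastic Process. Appl.* 54 (1994).

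[MP] M. Michelen, W. Perkins, Analyticity for classical gasses via recursion, arXiv:2008.00972.

[MR] Z.-M. Ma, M. Röckner, *Introduction to the Theory of (Non-Symmetric) Dirichlet Forms*, Springer, 1992.

[MT] F. Martinelli, C. Toninelli, Towards a universality picture for the relaxation to equilibrium of kinetically constrained models, *Ann. Probab.* 47 (2019).

[NZ] X. X. Nguyen, H. Zessin, Integral and differential characterizations of the Gibbs process, *Math. Nachr.* 88 (1979).

[Os1] H. Osada, An invariance principle for Markov processes and Brownian particles with singular interaction, *Ann. Inst. H. Poincaré Probab. Statist.* 34 (1998).

[Os2] H. Osada, Tagged particle processes and their non-explosion criteria, arXiv:0905.3973.

[Ru] D. Ruelle, Superstable interactions in classical statistical mechanics, *Comm. Math. Phys.* 18 (1970).
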